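# Calculational Design of a Complete Logic of Interprocedural Herbrand Equalities by Abstract Interpretation

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Herbrand equality is an equality between program expressions that holds whatever the operators mean. We prove that all Herbrand equalities valid at a program point can be computed for recursive programs with global and local variables and operators of any arity. Exact algorithms were known only for restricted classes of programs. Our algorithm comes from a program logic whose theory abstracts the relational semantics into two-sided linear equations over the skew field of fractions of the Weyl algebra. This abstraction is exact for every program construct, and its elements are finitely generated. Fixpoint induction therefore yields a sound and complete proof system with finite, checkable proofs. We also decide disjunctions of Herbrand equalities and the equivalence of L-attributed tree transducers.

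**Keywords:** program logic, Herbrand equality, value numbering, interprocedural analysis, fixpoint induction, abstract interpretation

## 1 Introduction

Two expressions are *Herbrand equal* at a program point if they have the same value there on every path and under every interpretation of the operators. Finding these equalities is the exact form of global value numbering. Without procedures, the problem has been solvable since Kildall [13]. With recursive procedures, its decidability was left open by Müller-Olm, Seidl, and Steffen [20] and by later work [8, 10, 22]. As far as we know, it has remained open. We settle it.

> **Main theorem.** For recursive programs with global and local variables, value parameters, nondeterministic branching, and operators of any arity, the validity of a Herbrand equality at a program point is decidable. A finite basis of all valid equalities is computable.

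Tests are treated as nondeterministic choices, as usual. Interpreting equality tests makes the problem undecidable even without procedures [18].

### 1.1 The Classic Approach by Unification

Without procedures, the weakest precondition of an equality is a conjunction of equalities. Unification puts it in solved form, and a solved form can be strengthened only boundedly often.

A procedure summary must instead describe the effect of a call on unknown terms. This leads to equations with context variables. They have been handled for equalities with a constant and for side-effect-free functions [20], for unary operators [10], for a restricted class of recursive programs [8], and for assignments whose right-hand side contains at most one variable [22]. In general they are second-order unification problems, whose solvability is undecidable even with ground arguments [14].

### 1.2 The Approach by Abstraction of the Semantics

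We follow the method of Cousot [2]. One first fixes the true formulas of a logic, called its theory, as an abstraction of the program semantics. The proof rules are then calculated by fixpoint abstraction and fixpoint induction. The design effort thus goes into choosing the abstraction.

We represent an execution by a matrix over a ring $D$, and a set of executions by the linear equations that these matrices satisfy. A recursive call has code both before and after it, so the equations need coefficients on both sides of the unknowns. We require three properties.

1. $D$ contains a free algebra, so that different terms have different representations.
2. $D$ is a skew field, so that sequential composition is abstracted exactly.
3. Every system of two-sided linear equations over $D$ is generated by a finite subsystem, so that invariants are finite.

Commutative fields fail (1), and the free algebra itself fails (2) and (3). The skew field of fractions of the Weyl algebra has all three properties.

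### 1.3 The Structure of the Paper

Part I defines the semantics and the theory of the logic. Part II calculates the proof system and applies it. The symbol Ⓐ marks statements proved in the appendix, which also discusses related work.

# Part I: Design of the Theory by Abstraction of the Semantics of Recursive Programs

## I.1 Relational Semantics

### I.1.1 Programs

Let $\Omega$ be a finite ranked signature with at least one constant. The variables $x_1,\dots,x_g$ are global and $x_{g+1},\dots,x_n$ are local. Let $\mathbb T$ be the set of terms over $\Omega$ and these variables.

An execution is described by a substitution $s\in\mathbb S\triangleq\mathbb T^n$, where $s_i$ gives the final value of $x_i$ in terms of the initial values. We write $e[s]$ for the term $e$ with each $x_i$ replaced by $s_i$. Sequential composition and the restoration of local variables are

$$(s;s')_i\triangleq s'_i[s],\qquad \mathsf{blk}(s)_i\triangleq\begin{cases}s_i&\text{if } i\le g,\\ x_i&\text{if } i>g.\end{cases}\tag{1}$$

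A *program* is a finite set $\mathcal N$ of names with finitely many productions of the forms

$$P\to s,\qquad P\to Q;R,\qquad P\to\{Q\}.$$

They denote a parallel assignment, a sequence, and a block that restores the local variables on exit. Several productions for one name denote a nondeterministic choice.

A structured program takes this form once each of its statements is given a name, so we use longer right-hand sides freely. A loop is $P\to\mathtt{skip}$, $P\to Q;P$. A call with value parameters is a block that assigns local variables and then runs the procedure body. Results are returned in global variables.

### I.1.2 Fixpoint Semantics

The semantics is $[\![\cdot]\!]\triangleq\mathsf{lfp}^{\subseteq}F\in\mathcal N\to\wp(\mathbb S)$, where the operations (1) are extended to sets and

$$F(\mathcal S)(P)\triangleq\{s\mid P\to s\}\ \cup\bigcup_{P\to Q;R}\mathcal S(Q);\mathcal S(R)\ \cup\bigcup_{P\to\{Q\}}\mathsf{blk}(\mathcal S(Q)).\tag{2}$$

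### I.1.3 Herbrand Equalities

Assertion terms may also contain variables $\underline x_i$ for the initial values. For such terms, $e[s]$ replaces $x_i$ by $s_i$ and $\underline x_i$ by $x_i$. The equality $e=e'$ is *valid for $P$* if $e[s]$ and $e'[s]$ are the same term for every $s\in[\![P]\!]$.

**Remark I.1.1** *(On program points and unknown values).* To reason at the entry of a name $U$, including under pending calls, add a name $P^U$ for each $P$ and the following productions:

- $U^U\to\mathtt{skip}$;
- $P^U\to Q^U$ and $P^U\to Q;R^U$ for each $P\to Q;R$;
- $P^U\to Q^U$ for each $P\to\{Q\}$.

Then $[\![P^U]\!]$ consists of the partial executions of $P$ that stop on entering $U$.

An assignment $x={?}$ of an arbitrary ground term is $G;\,x=r$. Here $r$ is a fresh global variable, the $y_l$ are fresh local variables, and each $f\in\Omega$ of arity $k$ contributes

$$G\to\{G;\,y_1=r;\,\dots;\,G;\,y_k=r;\,r=f(y_1,\dots,y_k)\}.$$

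It is therefore enough to study validity at the exit of a name. ∎

**Example I.1.2.** With global variables $x,y,w$, consider

$$\mathit{Main}\to y=x;\,P\qquad P\to\mathtt{skip}\qquad P\to x=f(x,w);\,P;\,y=f(y,w).$$

The equality $x=y$ is valid for $\mathit{Main}$, because $P$ applies the context $f(\cdot,w)$ equally often to $x$ and to $y$. However, the Herbrand equalities valid for $P$ are only the consequences of $w=\underline w$. So these equalities are too weak to serve as summaries. ∎

## I.2 The Skew Field of Coefficients

All tensor products are over $\mathbb Q$. The Weyl algebra is $A\triangleq\mathbb Q\langle z,\partial\rangle/(\partial z-z\partial-1)$, and $A_k\triangleq A^{\otimes k}$. We use the following textbook facts [17, Chs. 1–2].

- The monomials $z^i\partial^j$ form a basis of $A$, and $A_k$ is isomorphic to its opposite ring.
- $A_k$ is a left and right Noetherian domain.
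- Hence $A_k$ has a skew field of fractions $D_k$. Any finite subset of $D_k$ has a common left denominator and a common right denominator in $A_k$.

We write $D\triangleq D_1$. The cases $k>1$ are needed only in Sect. II.4.2.

**Lemma I.2.1 (Freeness) Ⓐ.** *Let $g_i\triangleq\partial^{-1}(z-i)^{-1}\in D$ for $i=1,2,\dots$. The products $g_{i_1}\cdots g_{i_m}$, $m\ge0$, are linearly independent over $\mathbb Q$.*

The existence of a free algebra in $D$ is due to Makar-Limanov [15]. We give a direct proof for these generators.

A *bimodule* in $(D_k\otimes D_k)^m$ is a $\mathbb Q$-subspace closed under the componentwise operations $c\cdot(a\otimes b)\cdot d\triangleq ca\otimes bd$, for $c,d\in D_k$.

**Lemma I.2.2 (Finite generation) Ⓐ.** *Every bimodule in $(D_k\otimes D_k)^m$ is finitely generated.*

**Lemma I.2.3 (Effectiveness) Ⓐ.** *The operations of $D_k$ are computable, and equality is decidable in every tensor power of $D_k$.*

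## I.3 The Design of the Theory by Composing Two Abstractions

### I.3.1 Substitutions to Matrices

For each $f\in\Omega$ of arity $k$, choose letters $f_0,\dots,f_k$ among the $g_i$, all these letters being distinct. Let $u_0,\dots,u_n$ be the unit rows of length $n+1$. A term of $\mathbb T$ is represented by the row

$$\lfloor x_i\rfloor\triangleq u_i,\qquad\lfloor f(e_1,\dots,e_k)\rfloor\triangleq f_0u_0+\sum_{l=1}^kf_l\lfloor e_l\rfloor.\tag{3}$$

A substitution $s$ is represented by the matrix $\lfloor s\rfloor$ with rows $u_0,\lfloor s_1\rfloor,\dots,\lfloor s_n\rfloor$. In particular, $\lfloor s\rfloor_{00}=1$.

**Lemma I.3.1 (Faithfulness) Ⓐ.**

*(a) $\lfloor e[s]\rfloor=\lfloor e\rfloor\lfloor s\rfloor$ for $e\in\mathbb T$, and so $\lfloor s;s'\rfloor=\lfloor s'\rfloor\lfloor s\rfloor$.*

*(b) If $\lfloor e\rfloor=\lfloor e'\rfloor$ then $e=e'$.*

### I.3.2 Sets of Matrices to Two-Sided Equations

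The space of *forms* is $\mathcal L\triangleq\bigoplus_{0\le i,j\le n}D\otimes D$. We write $aZ_{ij}b$ for $a\otimes b$ in component $(i,j)$. A form is evaluated at a matrix $M$ by $(aZ_{ij}b)(M)\triangleq aM_{ij}b$, extended additively.

The bimodule generated by $J\subseteq\mathcal L$ is written $\langle J\rangle$. It consists of the finite sums of elements $c\psi d$ with $\psi\in J$ and $c,d\in D$.

The abstract domain $\mathbb A$ is the complete lattice of bimodules in $\mathcal L$. It is ordered by $\sqsubseteq\ \triangleq\ \supseteq$, since more equations describe fewer executions. Define

$$\alpha(S)\triangleq\{\varphi\in\mathcal L\mid\forall s\in S.\ \varphi(\lfloor s\rfloor)=0\},\qquad\gamma(\mathcal J)\triangleq\{s\in\mathbb S\mid\forall\varphi\in\mathcal J.\ \varphi(\lfloor s\rfloor)=0\}.\tag{4}$$

Each $\alpha(S)$ is a bimodule, and $\alpha(S)\sqsubseteq\mathcal J\Leftrightarrow S\subseteq\gamma(\mathcal J)$. So (4) is a Galois connection between $\langle\wp(\mathbb S),\subseteq\rangle$ and $\langle\mathbb A,\sqsubseteq\rangle$. We extend it pointwise to functions on $\mathcal N$.

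### I.3.3 The Theory of the Logic

A formula $P:J$ consists of a name $P$ and a finite set $J$ of forms. The theory of the logic is

$$\mathcal T\triangleq\{P:J\mid J\subseteq\alpha([\![P]\!])\}.\tag{5}$$

To express equalities, associate with each assertion term $e$ the forms $\Phi_j(e)$, for $0\le j\le n$, where $\delta$ is the Kronecker symbol:

$$\Phi_j(x_i)\triangleq Z_{ij},\qquad\Phi_j(\underline x_i)\triangleq\delta_{ij}Z_{00},\qquad\Phi_j(f(e_1,\dots,e_k))\triangleq\delta_{0j}f_0Z_{00}+\sum_lf_l\Phi_j(e_l).$$

Let $J_{e,e'}\triangleq\{\Phi_j(e)-\Phi_j(e')\mid0\le j\le n\}$.

**Proposition I.3.2.** *We have $e[s]=e'[s]$ if and only if all forms of $J_{e,e'}$ vanish at $\lfloor s\rfloor$. Hence $e=e'$ is valid for $P$ if and only if $(P:J_{e,e'})\in\mathcal T$.*

*Proof.* By induction on $e$, using (3) and $\lfloor s\rfloor_{00}=1$, the value $\Phi_j(e)(\lfloor s\rfloor)$ is entry $j$ of $\lfloor e[s]\rfloor$. Apply Lem. I.3.1(b). □

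# Part II: Design of the Proof Rules by Calculus

We first express $\alpha([\![\cdot]\!])$ as a fixpoint. We then approximate this fixpoint by induction and read the resulting conditions as a deductive system.

## II.1 Fixpoint Abstraction

### II.1.1 Blocks

Define the bimodule map $\beta:\mathcal L\to\mathcal L$ by

$$\beta(aZ_{ij}b)\triangleq\begin{cases}aZ_{ij}b&\text{if } i\le g,\\ \delta_{ij}\,aZ_{00}b&\text{if } i>g.\end{cases}$$

By (1), $\varphi(\lfloor\mathsf{blk}(s)\rfloor)=(\beta\varphi)(\lfloor s\rfloor)$. Therefore

$$\alpha(\mathsf{blk}(S))=\{\varphi\mid\beta\varphi\in\alpha(S)\}.\tag{6}$$

### II.1.2 Sequential Composition

The space of *bilinear forms* is $\mathcal B\triangleq\bigoplus_{i,j,k,l}D\otimes D\otimes D$. Its generators are written $aZ'_{ij}cZ_{kl}b$, and their value at a pair $(M',M)$ of matrices is $aM'_{ij}cM_{kl}b$. Define, additively,

$$(aZ_{ij}b)\star(cZ_{kl}d)\triangleq aZ'_{ij}(bc)Z_{kl}d,\qquad\Delta(aZ_{ij}b)\triangleq\sum_kaZ'_{ik}Z_{kj}b.$$

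Then $\Delta:\mathcal L\to\mathcal B$ is a bimodule map, and

$$(\psi c)\star\chi=\psi\star(c\chi),\qquad(\psi\star\chi)(M',M)=\psi(M')\chi(M),\qquad(\Delta\varphi)(M',M)=\varphi(M'M).\tag{7}$$

For bimodules $\mathcal J'$ and $\mathcal J$, let $\mathcal J'\star\mathcal J$ be the set of finite sums of products $\psi\star\chi$ with $\psi\in\mathcal J'$ and $\chi\in\mathcal J$. Note that $\mathcal B=\mathcal L\star\mathcal L$.

The next lemma says that every bilinear identity between two independent executions follows formally from the linear identities of each.

**Lemma II.1.1 (Separation).** *Let $S,S'\subseteq\mathbb S$ and $\Theta\in\mathcal B$. Then $\Theta(\lfloor s'\rfloor,\lfloor s\rfloor)=0$ for all $s'\in S'$ and $s\in S$ if and only if*

$$\Theta\in\alpha(S')\star\mathcal L+\mathcal L\star\alpha(S).$$

*Proof.* The "if" direction follows from (7).

Conversely, write $\Theta=\sum_{i=1}^m\psi_i\star\chi_i$. Since $D$ is a skew field, $\mathcal L/\alpha(S)$ is a left $D$-vector space. Renumber the terms so that the classes of $\chi_1,\dots,\chi_r$ form a basis of the span of the classes of all the $\chi_i$.

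Each remaining $\chi_i$ is a left combination of $\chi_1,\dots,\chi_r$ plus an element of $\alpha(S)$. Moving the coefficients across $\star$ by (7) gives

$$\Theta=\sum_{i=1}^r\psi'_i\star\chi_i+\Theta_0\quad\text{with }\Theta_0\in\mathcal L\star\alpha(S).$$

Fix $s'\in S'$. For every $s\in S$, both $\Theta$ and $\Theta_0$ vanish at $(\lfloor s'\rfloor,\lfloor s\rfloor)$. So the form $\sum_{i\le r}\psi'_i(\lfloor s'\rfloor)\,\chi_i$ belongs to $\alpha(S)$. By independence, $\psi'_i(\lfloor s'\rfloor)=0$ for all $i\le r$. As $s'$ was arbitrary, each $\psi'_i$ belongs to $\alpha(S')$. □

We can now calculate the abstraction of a sequence.

$$\begin{aligned}
&\alpha(S;S')\\
={}&\{\varphi\mid\forall s\in S,\,s'\in S'.\ \varphi(\lfloor s'\rfloor\lfloor s\rfloor)=0\}&&\{\text{(4) and Lem. I.3.1(a)}\}\\
={}&\{\varphi\mid\forall s\in S,\,s'\in S'.\ (\Delta\varphi)(\lfloor s'\rfloor,\lfloor s\rfloor)=0\}&&\{\text{by (7)}\}\\
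={}&\{\varphi\mid\Delta\varphi\in\alpha(S')\star\mathcal L+\mathcal L\star\alpha(S)\}&&\{\text{Lem. II.1.1}\}
\end{aligned}\tag{8}$$

### II.1.3 The Abstract Fixpoint Semantics

For $\mathcal I\in\mathcal N\to\mathbb A$, let $F^\sharp(\mathcal I)(P)$ be the set of forms $\varphi$ satisfying

$$\begin{array}{ll}
\varphi(\lfloor s\rfloor)=0&\text{for every }P\to s,\\
\Delta\varphi\in\mathcal I(R)\star\mathcal L+\mathcal L\star\mathcal I(Q)&\text{for every }P\to Q;R,\\
\beta\varphi\in\mathcal I(Q)&\text{for every }P\to\{Q\}.
\end{array}\tag{9}$$

This set is a bimodule, because evaluation, $\Delta$, and $\beta$ are bimodule maps. The function $F^\sharp$ is increasing.

**Theorem II.1.2 (Exact abstraction).** $\alpha([\![\cdot]\!])=\mathsf{lfp}^{\sqsubseteq}F^\sharp$.

*Proof.* The abstraction $\alpha$ maps unions to intersections. So (2), (6), and (8) give $\alpha\circ F=F^\sharp\circ\alpha$. If increasing functions on complete lattices commute with the lower adjoint of a Galois connection, that adjoint maps the least fixpoint of the first to the least fixpoint of the second [2, 3]. □

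## II.2 Fixpoint Induction with Finite Invariants

We use Park induction [21]: for an increasing function $h$ on a complete lattice, $\mathsf{lfp}\,h\sqsubseteq p$ holds if and only if $h(i)\sqsubseteq i\sqsubseteq p$ for some $i$.

A family $I=(I_P)_{P\in\mathcal N}$ of finite sets of forms is *inductive* if every $\varphi\in I_P$, for every name $P$, satisfies (9) with $\mathcal I(Q)=\langle I_Q\rangle$ for all $Q$.

**Theorem II.2.1 (Finite invariants).** *$(P:J)\in\mathcal T$ if and only if $J\subseteq\langle I_P\rangle$ for some inductive family $I$.*

*Proof.*

$$\begin{aligned}
&(P:J)\in\mathcal T\\
\Leftrightarrow{}&(\mathsf{lfp}^{\sqsubseteq}F^\sharp)(P)\sqsubseteq\langle J\rangle&&\{\text{(5) and Th. II.1.2}\}\\
\Leftrightarrow{}&\exists\mathcal I.\ F^\sharp(\mathcal I)\sqsubseteq\mathcal I\ \wedge\ \mathcal I(P)\sqsubseteq\langle J\rangle&&\{\text{Park, with bound }\{0\}\text{ at the other names}\}\\
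\Leftrightarrow{}&\exists\mathcal I.\ (\forall Q.\ \mathcal I(Q)\subseteq F^\sharp(\mathcal I)(Q))\ \wedge\ J\subseteq\mathcal I(P)&&\{\text{def. }\sqsubseteq\}\\
\Leftrightarrow{}&\exists I\text{ inductive}.\ J\subseteq\langle I_P\rangle&&\{\text{Lem. I.2.2}\}
\end{aligned}$$

In the last step, $I_Q$ is a finite generating set of $\mathcal I(Q)$. Checking the generators suffices because $F^\sharp(\mathcal I)(Q)$ is a bimodule. □

**Remark II.2.2** *(On iteration versus induction).* The iterates of $F^\sharp$ form a descending chain of bimodules, whereas Lem. I.2.2 bounds only ascending chains. We do not claim that the iteration terminates. Induction needs only that its limit be finitely generated. ∎

## II.3 The Deductive Systems

As in [2], Aczel's correspondence [1] turns Th. II.2.1 into an axiom whose side conditions we write as premises. The first three premises range over all productions of the program.

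$$\frac{\begin{array}{l}
\forall(U\to s).\ \forall\varphi\in I_U.\ \ \varphi(\lfloor s\rfloor)=0\\
\forall(U\to Q;R).\ \forall\varphi\in I_U.\ \ \Delta\varphi\in\langle I_R\rangle\star\mathcal L+\mathcal L\star\langle I_Q\rangle\\
\forall(U\to\{Q\}).\ \forall\varphi\in I_U.\ \ \beta\varphi\in\langle I_Q\rangle\\
\forall\varphi\in J.\ \ \varphi\in\langle I_P\rangle
\end{array}}{\vdash P:J}\tag{10}$$

A *proof* consists of the finite sets $I_U$ and, for each membership in (10), an explicit finite sum that witnesses it.

The same correspondence turns (2) into a system for deriving executions, to which we add a rule for disproofs.

$$\frac{P\to s}{P\ni s}\qquad\frac{P\to Q;R\quad Q\ni s\quad R\ni s'}{P\ni s;s'}\qquad\frac{P\to\{Q\}\quad Q\ni s}{P\ni\mathsf{blk}(s)}\qquad\frac{P\ni s\quad\varphi\in J\quad\varphi(\lfloor s\rfloor)\neq0}{\vdash\neg(P:J)}\tag{11}$$

**Theorem II.3.1.** *System (10) is sound and complete for $\mathcal T$, and system (11) is sound and complete for its complement. Membership in $\mathcal T$ is decidable, uniformly in the program.*

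*Proof.* The first claim is Th. II.2.1. The operator $F$ is continuous, so $P\ni s$ is derivable exactly when $s\in[\![P]\!]$. This gives the second claim.

Proofs in both systems are finite objects. Checking one requires finitely many equality tests in $D$, $D\otimes D$, and $D\otimes D\otimes D$, which are decidable by Lem. I.2.3. Enumerate the proofs of both systems in parallel. Exactly one of $P:J$ and $\neg(P:J)$ has a proof, and it will be found. □

**Example II.3.2.** We continue Ex. I.1.2, writing forms as equations and a constant $c$ for $cZ_{00}$. In every execution of $P$, rows $0$ and $w$ are unit rows and $Z_{xy}=Z_{yx}=0$. The rest of the invariant is

$$\begin{gathered}Z_{xx}=Z_{yy},\qquad Z_{x0}=Z_{y0},\qquad Z_{xw}=Z_{yw},\qquad f_1Z_{xx}=Z_{xx}f_1,\\
f_0+f_1Z_{x0}=Z_{x0}+Z_{xx}f_0,\qquad f_2+f_1Z_{xw}=Z_{xw}+Z_{xx}f_2.\end{gathered}$$

These equations hold for $\mathtt{skip}$. The recursive production transforms the entries by

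$$\begin{aligned}(Z_{x0},Z_{xx},Z_{xw})&\mapsto(Z_{x0}+Z_{xx}f_0,\ Z_{xx}f_1,\ Z_{xw}+Z_{xx}f_2),\\
(Z_{y0},Z_{yy},Z_{yw})&\mapsto(f_0+f_1Z_{y0},\ f_1Z_{yy},\ f_2+f_1Z_{yw}),\end{aligned}$$

which preserves them. The first three equations give $x=y$ for $\mathit{Main}$. The last three, which are two-sided, make the invariant inductive. ∎

## II.4 Applications

### II.4.1 Application I: Checking and Inferring All Herbrand Equalities

Together with Rem. I.1.1, the following result is the main theorem.

**Theorem II.4.1.** *It is decidable whether $e=e'$ is valid for $P$. Moreover, one can either report that $[\![P]\!]=\emptyset$ or compute a substitution $\theta$ such that $e=e'$ is valid for $P$ exactly when $e\theta$ and $e'\theta$ are the same term.*

*Proof.* Decidability follows from Prop. I.3.2 and Th. II.3.1.

Whether $[\![P]\!]$ is empty is an emptiness problem for a context-free grammar. Suppose it is not empty. Compute some $s^0\in[\![P]\!]$, and let $h$ be the largest size of a component of $s^0$. If $v=t$ is valid and $v$ is a variable, then $|t|\le|t[s^0]|=|v[s^0]|\le h$. So the set $B$ of valid equalities of this shape is finite, and we compute it by testing every candidate.

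Every execution of $P$ unifies $B$. Let $\theta$ be a most general unifier of $B$. If $e\theta=e'\theta$, then $e=e'$ is valid, since every execution is an instance of $\theta$.

Conversely, let $e=e'$ be valid, and let $\eta$ be an idempotent most general unifier of $e$ and $e'$. Every execution unifies $e$ and $e'$, so it satisfies $v=v\eta$ for every variable $v$. These equalities therefore belong to $B$. Hence $e\theta=e\eta\theta=e'\eta\theta=e'\theta$. □

### II.4.2 Application II: Disjunctions of Equalities

A positive Boolean combination of equalities is valid for $P$ if every $s\in[\![P]\!]$ satisfies it. Different executions may satisfy different disjuncts.

**Theorem II.4.2 Ⓐ.** *Validity of positive Boolean combinations of Herbrand equalities is decidable.*

Negation cannot be added. With unary operators and a single loop, the validity of $x\neq y$ already encodes the unsolvability of a Post correspondence problem.

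### II.4.3 Application III: Equivalence of L-Attributed Tree Transducers

An *L-attributed tree transducer* gives each node of an input tree finitely many inherited and synthesized attributes, whose values are ground terms. For each input symbol, it specifies:

- each inherited attribute of the $j$-th child, as a term over the inherited attributes of the node and the synthesized attributes of children $1,\dots,j-1$;
- each synthesized attribute of the node, as a term over its inherited attributes and the synthesized attributes of all its children.

The inherited attributes of the root are fixed ground terms. The output is a designated synthesized attribute of the root. Attributes may be copied and nested without restriction.

**Theorem II.4.3 Ⓐ.** *It is decidable whether two L-attributed tree transducers agree on every tree of a given regular tree language.*

## II.5 Conclusion

Herbrand equalities of recursive programs can be computed exactly. The algorithm comes from an abstraction that is rich enough to commute with the semantics and whose elements are still finitely generated.

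Our procedure is a search for a proof or a disproof, and we obtain no complexity bound. The method also relies on each call contributing its matrix once, in an order shared by both sides of the equality. It therefore does not decide the equivalence of arbitrary attributed or macro tree transducers [4, 6], where one subtree may be evaluated repeatedly and the equations become nonlinear.

# Appendix

## A Proofs

**Proof of Lem. I.2.1.** The skew field $D$ contains $K=\mathbb Q(z)$ and the ring $K[\partial]$ of differential operators, in which $\partial c=c\partial+c'$. Consider the left $K[\partial]$-module $D/K[\partial]\partial$. For a word $\pi=i_1\cdots i_m$, let $e_\pi$ be the class of $g_{i_1}\cdots g_{i_m}$. Then

$$e_\varepsilon\neq0,\qquad\partial e_\varepsilon=0,\qquad\partial e_{i\pi}=(z-i)^{-1}e_\pi.$$

The first property holds because every nonzero element of $K[\partial]\partial$ has positive degree in $\partial$. We show that the $e_\pi$ are linearly independent over $K$, which implies the lemma.

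Suppose $\sum_\pi c_\pi e_\pi=0$ is a nontrivial relation. Choose it so that the greatest length $m$ of a word with nonzero coefficient is minimal, and then so that the number of such words of length $m$ is minimal. Since $e_\varepsilon\ne0$, we have $m\ge1$. Divide the relation so that one word of length $m$ has coefficient $1$. Applying $\partial$ gives

$$\sum_\pi\Big(c'_\pi+\sum_i\frac{c_{i\pi}}{z-i}\Big)e_\pi=0.$$

A word $\pi$ of length $m$ now has coefficient $c'_\pi$, and at least one coefficient that was nonzero has become zero. By minimality, the new relation is trivial.

So $c_\pi\in\mathbb Q$ whenever $|\pi|=m$. For $|\pi|=m-1$, we get $-c'_\pi=\sum_ic_{i\pi}/(z-i)$. The derivative of a rational function has zero residue at every point, so all these $c_{i\pi}$ are $0$. This contradicts the normalization. □

**Proof of Lem. I.2.2.** Let $N$ be a bimodule, and put $N_0=N\cap(A_k\otimes A_k)^m$. Under left and right multiplication by $A_k$, the space $(A_k\otimes A_k)^m$ is a free left module of rank $m$ over $A_k\otimes A_k^{\mathrm{op}}\cong A_{2k}$. This ring is Noetherian, so the submodule $N_0$ has a finite generating set $J$.

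Let $\varphi\in N$. Take a common left denominator $a$ of its left tensor factors and a common right denominator $b$ of its right tensor factors. Then $a\varphi b\in N_0$. Hence $\varphi=a^{-1}(a\varphi b)b^{-1}$ belongs to the bimodule generated by $J$. □

**Proof of Lem. I.2.3.** Arithmetic in $A_k$ is computable on the monomial basis. Represent elements of $D_k$ as $a^{-1}b$ with $a,b\in A_k$ and $a\ne0$. For $a\neq0$ and any $b$, there exist $c\ne0$ and $d$ with $cb=da$, and they can be found by enumeration. This yields common left denominators, sums, and products. The inverse of a nonzero $a^{-1}b$ is $b^{-1}a$.

To test an element of $D_k^{\otimes m}$ for zero, multiply each tensor position on the left by a common denominator of the factors in that position. This is a linear bijection of $D_k^{\otimes m}$. The result lies in the subspace $A_k^{\otimes m}$, where we compare coefficients on the monomial basis. □

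**Proof of Lem. I.3.1.** (a) This follows by induction on $e$ from $u_i\lfloor s\rfloor=\lfloor s_i\rfloor$ and $u_0\lfloor s\rfloor=u_0$.

(b) By Lem. I.2.1, each entry of $\lfloor e\rfloor$ is a unique linear combination of words in the letters. We recover $e$ from these words by induction.

The empty word occurs in $\lfloor e\rfloor$ exactly when $e$ is a variable $x_i$, and then it occurs only in entry $i\ge1$. If $e=f(e_1,\dots,e_k)$, the only one-letter word in entry $0$ is $f_0$, which identifies $f$. The row $\lfloor e_l\rfloor$ is then obtained by keeping the words that begin with $f_l$ and deleting that first letter. □

**Proof of Th. II.4.2.** By conjunctive normal form, it suffices to treat a disjunction of $k$ equalities. Let $J_1,\dots,J_k$ be their sets of forms from Prop. I.3.2.

Sections II.1–II.3 use only the following facts.

1. The coefficients form a skew field satisfying Lems. I.2.2 and I.2.3.
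2. The map $\lfloor\cdot\rfloor$ is computable and satisfies $\lfloor s;s'\rfloor=\lfloor s'\rfloor\lfloor s\rfloor$.
3. Each entry of $\lfloor\mathsf{blk}(s)\rfloor$ is either always $0$, or is the entry of $\lfloor s\rfloor$ at a position independent of $s$. This defines $\beta$.

The $k$ copies of $D$ in $D_k$ commute, giving a ring map $D^{\otimes k}\to D_k$. This map is injective, because clearing denominators in each factor reduces the question to the inclusion $A_k\subseteq D_k$.

Replace $D$ by $D_k$, and $\lfloor s\rfloor$ by its Kronecker power, whose entries are $\lfloor s\rfloor_{i_1j_1}\otimes\cdots\otimes\lfloor s\rfloor_{i_kj_k}$. Facts 1–3 remain true, so Th. II.3.1 holds for forms in these entries.

For $\varphi_l\in J_l$, the tensor $\varphi_1(\lfloor s\rfloor)\otimes\cdots\otimes\varphi_k(\lfloor s\rfloor)$ is the value of one such form, and it is zero exactly when one of its factors is zero. All these finitely many forms therefore vanish at $s$ exactly when, for some $l$, every form of $J_l$ vanishes at $\lfloor s\rfloor$. This is the condition that $s$ satisfies the disjunction. □

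**Proof of Th. II.4.3.** Take the disjoint union of the attributes of the two transducers. Use global variables $\mathit{syn}$ for the synthesized attributes. Use local variables $\mathit{inh}$ for the inherited attributes and $\mathit{sv}_1,\mathit{sv}_2,\dots$ for the saved results of the children.

Take a bottom-up tree automaton for the language. For each transition $\sigma(q_1,\dots,q_k)\to q$, add the production

$$E_q\to\{\,\{\mathit{inh}=t_1;\,E_{q_1}\};\,\mathit{sv}_1=\mathit{syn};\ \dots;\ \{\mathit{inh}=t_k;\,E_{q_k}\};\,\mathit{sv}_k=\mathit{syn};\ \mathit{syn}=t_0\,\}.$$

Here $t_j(\mathit{inh},\mathit{sv}_1,\dots,\mathit{sv}_{j-1})$ is the tuple of rules for the inherited attributes of child $j$. The tuple $t_0(\mathit{inh},\mathit{sv}_1,\dots,\mathit{sv}_k)$ gives the rules for the synthesized attributes.

By induction on trees, the executions of $E_q$ correspond to the input trees accepted in state $q$. Each leaves the local variables unchanged and sets $\mathit{syn}$ to the synthesized attributes of its tree, as terms over $\mathit{inh}$.

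Let $\mathit{Main}$ assign the root values to $\mathit{inh}$ and then run $E_q$ for some final state $q$. The transducers agree on the language exactly when the equality of their two output variables is valid for $\mathit{Main}$. Apply Th. II.4.1. □

## B Related Work

The design method is that of [2]: define the theory by abstraction, then obtain the rules by fixpoint abstraction, fixpoint induction, and Aczel's correspondence. That paper considers neither procedures nor decidability.

The closest results are the exact interprocedural analyses [8, 10, 20, 22]. Theorem II.4.1 removes their restrictions on operators, side effects, and recursion, although it does not provide the efficient algorithms available in some of those cases. The related one-context unification problem is studied in [7]. Disjunctions were decided for programs without procedures in [18]. For attribute systems, equivalence was known to be decidable in non-nested cases [4, 16].

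Several ingredients come from earlier work.

- Interpreting uninterpreted operators linearly, as in (3), is the idea of random interpretation [9].
- Summarizing procedures by linear spaces of matrices is due to Müller-Olm and Seidl [19], for commutative coefficients.
- Harju and Karhumäki [11] embedded noncommutative coefficients in a skew field to decide the equivalence of multitape automata. One-sided dimension suffices there.
- Searching in parallel for a counterexample and for a finitely generated inductive invariant follows the use of Hilbert's basis theorem in [23].
- The proof of Lem. I.2.1 adapts the classical argument for the linear independence of hyperlogarithms; see [5].
- The facts about unifiers used in Th. II.4.1 are standard; see [12].

What we add is the use of the Weyl skew field to make two-sided invariants finite, together with the exact rule (8) that makes them checkable.
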